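\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\def\Im{\mathop{\rm Im}\nolimits}
\def\Re{\mathop{\rm Re}\nolimits}
\def\dist{\mathop{\rm dist}\nolimits}
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\D{\mathcal D}
\def\T{\mathcal T}
\def\cH{\mathcal H}
\def\ve{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}
\numberwithin{equation}{section}

\title[Semiglobal solvability under condition $(\Psi)$]{Semiglobal and $C^\infty$ solvability\\ under condition $(\Psi)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study pseudo-differential operators which satisfy the Nirenberg--Treves condition $(\Psi)$ and H\"ormander's non-trapping condition over a compact set. We prove that, under finitely many compatibility conditions, $Pu=f$ can be solved near this set with a loss of at most $5/4$ derivatives, and that $u$ can be taken smooth if $f$ is smooth. In particular, $(\Psi)$ gives smooth local solutions for operators of principal type.
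\end{abstract}

\maketitle

\section{Introduction and main result}

Let $P$ be a properly supported classical pseudo-differential operator of order $m$ on a smooth manifold $M$, with complex principal symbol $p$. Given a compact set $K\subset M$, we want to solve
\begin{equation}\label{eq}
Pu=f\qquad\text{in a neighborhood of }K.
\end{equation}
A \emph{semi-bicharacteristic} is an oriented integral curve of the Hamilton field $H_{\Re qp}$ on which $\Re qp=0$ and $q\neq0$, for some $q\in C^\infty(T^*M\setminus0)$. Condition $(\Psi)$ of Nirenberg and Treves \cite{NT} requires that $\Im qp$ never changes sign from $-$ to $+$ along such a curve; see \cite[Section 26.4]{H2} for equivalent forms. By the theorem of Moyer and H\"ormander, proved in the same section, $(\Psi)$ near $K$ is necessary for the solvability of \eqref{eq}.

The stronger condition $(P)$, which forbids all changes of sign, is well understood. It implies local solvability by the work of Beals and Fefferman \cite{BF}. H\"ormander (\cite{H1}, \cite[Section 26.11]{H2}) proved that it gives solutions of \eqref{eq}, smooth ones for smooth $f$, under finitely many conditions on $f$ and the following non-trapping assumption:
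\begin{equation}\label{N}
\parbox{12cm}{every characteristic point over $K$ lies on a compact interval of a semi-bicharacteristic which has no characteristic endpoint over $K$.}
\end{equation}
For real symbols this goes back to Duistermaat and H\"ormander \cite{DH}.

Under $(\Psi)$ alone, local solvability was proved by Lerner \cite{L1} in dimension two and by Dencker \cite{D1} in general, with a loss of two derivatives with respect to the elliptic case. Dencker lowered the loss to $3/2+\epsilon$ and Lerner \cite{L3} to $3/2$; see \cite{D2}, \cite{D3} for extensions to systems and to operators of subprincipal type. A loss of only one derivative is in general impossible \cite{L2}. The solution of \cite[Theorem 1.2.2]{L3} exists in a small neighborhood of a point, which depends on the Sobolev exponent, so that theorem does not produce smooth solutions. To our knowledge it has remained open whether H\"ormander's theorem holds under $(\Psi)$, and even whether $(\Psi)$ gives smooth local solutions. We answer both questions:

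\begin{Th}\label{main}
Assume \eqref{N}, and assume $(\Psi)$ over a neighborhood of $K$. Then:
\begin{itemize}
\item[(i)] if $s\in\R$, $v\in\mathcal E'(K)$ and $P^*v\in H^s$, then $v\in H^{s+m-5/4}$;
\item[(ii)] $N(K)=\{v\in\mathcal E'(K):P^*v=0\}$ is a finite dimensional subspace of $C_c^\infty(M)$;
\item[(iii)] $K$ has a neighborhood $V$ such that, for every $s\in\R\cup\{+\infty\}$ and every $f\in H^s_{\rm loc}$ orthogonal to $N(K)$, there is $u\in H^{s+m-5/4}_{\rm loc}$ with $Pu=f$ in $V$.
\end{itemize}
\end{Th}

\begin{Cor}\label{cor}
Assume $(\Psi)$ near $x_0$, and $\partial_\xi p\ne0$ at the characteristic points over $x_0$. Then $x_0$ has a neighborhood in which $Pu=f$ has a $C^\infty$ solution for every $f\in C^\infty(M)$.
\end{Cor}

\begin{Rem}
Under \eqref{N}, condition $(\Psi)$ is thus necessary and sufficient for solvability at $K$. The point of Theorem~\ref{main} is that $K$ need not be small and that $V$ does not depend on $s$. The loss $5/4$ is a by-product of the proof. It is smaller than the loss in \cite{L3}, but we do not claim that it is optimal.
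\end{Rem}

\section{Idea of the proof and auxiliary tools}\label{s2}

Part (i) is proved by contradiction: its failure produces high frequency quasimodes of $P^*$, which we follow along a semi-bicharacteristic.

Our first step resembles an idea used by Ascanelli, Boiti and Zanghirati \cite{ABZ}, after Ichinose \cite{I}, to estimate from below a solution localized along a Hamiltonian trajectory. One cut-off does not control its own commutators, so they form a weighted sum over the derivatives of the cut-off, which does. We obtain the same effect with a localizing kernel that dominates all its derivatives. We use it in place of the Gaussian in the increasing multiplier $A(t)$ of Dencker and Lerner. The increments of $A$ then dominate those of $A^2$, and this leads in Section~\ref{s3} to an estimate which needs only an approximate sign condition. In Section~\ref{s4} we show that two families of Carleman weights preserve that condition, and deduce a propagation theorem on intervals of any length. Section~\ref{s5} concludes the proof.

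The signed distance, the form of the weight $\omega$ below, and the use of $(\Psi)$ to bound the Hessian are adapted from \cite{D1}, \cite{L3} and from the contributions of H\"ormander reported in \cite{L3}. The classes $S(g)$, the product $\#$ and the norms $\|\cdot\|_g$ are described in the Appendix. Until Proposition~\ref{energy} we quantize with a small fixed parameter $\hbar$.

\subsection{A localized sign function}
Primes on symbols denote derivatives in $X\in\R^{2n}$. Let $I$ be a compact interval, $0<\ve\le1$, and $k:I\to\N$ bounded and measurable. Let $f(t,X)$ be real, measurable in $t$ and bounded with all its $X$-derivatives, and set $w=1+|f|+|f'|$. We assume
\begin{equation}\label{f1}
|f'|\le C/\ve,\qquad |f''|\le C,\qquad |\partial_X^\alpha f|\le C\ve\quad(3\le|\alpha|\le N_0),
\end{equation}
and, at every $X$ and for all $t'\le t\le t''$ in $I$,
\begin{gather}
f(t')>1\ \Rightarrow\ f(t)\ge-1,\label{f2}\\
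f(t')>k(t)\ \Rightarrow\ f(t)\ge-2\sqrt{\ve w(t)},\qquad
f(t'')<-k(t)\ \Rightarrow\ f(t)\le2\sqrt{\ve w(t)}.\label{f3}
\end{gather}
Constants and symbol bounds depend only on $n$, unless a subscript, as in $C_k$ or $S_k$, shows that they depend also on $k(t)$. Only finitely many semi-norms are used, and this fixes $N_0=N_0(n)$. By Taylor's formula $w(X)\le Cw(Y)\jb{X-Y}^2$, and $f\in S(w)$.

Put $\Omega(t)=\bigcup_{t'\le t}\{f(t')>1\}$ and $Z(t)=\partial\Omega(t)$. Then $f(t)\ge-1$ in $\Omega(t)$, $f(t)\le1$ outside, and $|f(t)|\le1$ on $Z(t)$. With $[x]=\max(-1,\min(1,x))$, the function
\[
\sigma(t,X)=[\dist(X,\Omega(t)^c)-\dist(X,\Omega(t))]
\]
is nondecreasing in $t$ and $1$-Lipschitz in $X$.

Let $N=2n+3$ and $\Phi_j=c_j\jb X^{-jN}$, $j=1,2$, with $\int\Phi_j=1$. Since $|\partial^\alpha\Phi_j|\le C_\alpha\Phi_j$, we have, uniformly for bounded non-zero $g\ge0$,
\begin{equation}\label{dom}
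g*\Phi_j\ \text{ is a weight of exponent $jN$},\qquad g*\Phi_j\in S(g*\Phi_j).
\end{equation}
Define $a=\sigma*\Phi_1$, $s=a*\Phi_2$ and
\[
a_-(t)=\sup_{t'\le t}\Big(a(t')-\frac1{w(t')}\Big),\qquad
a_+(t)=\inf_{t''\ge t}\Big(a(t'')+\frac1{w(t'')}\Big).
\]
Both $a_\pm$ are nondecreasing in $t$, and $a_-\le a\le a_+$. Their difference
\begin{equation}\label{omega}
\omega(t)=a_+(t)-a_-(t)=\inf_{t'\le t\le t''}\Big(a(t'')-a(t')+\frac1{w(t')}+\frac1{w(t'')}\Big)
\end{equation}
is a weight of exponent $N$ by \eqref{dom}, and $w\omega\le2$.

If $\ell$ is a linear form of norm one, then $[\ell]*\Phi_1*\Phi_2=\beta(\ell)$, with a fixed odd function $\beta$ which is bounded with all its derivatives and has positive derivative. Hence $\ell/\beta(\ell)\in S(\jb X)$ and $\ell/\beta(\ell)\ge c$.

\subsection{Division by the sign function}
The time $t$ is fixed in this subsection.

\begin{Lemma}\label{flat}
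Take a point of $Z(t)$ as origin, let $w_0,\omega_0$ be the values of $w,\omega$ there, and put $\eta=\sqrt{w_0\omega_0}$. Then $\ve\le C_k\omega_0$, and for some linear form $\ell$ of norm one
\[
s-\beta(\ell)\in S_k(\omega_0\jb X^2),\qquad f-|f'(0)|\,\ell\in S_k(\eta\jb X^3).
\]
\end{Lemma}

\begin{proof}
If $\omega_0\ge c_k$, then $w_0\le2/c_k$ and any $\ell$ will do. So let $\omega_0$ be small. Choose $t_-\le t\le t_+$ for which the expression in \eqref{omega} is at most $2\omega_0$ at the origin. The Lipschitz functions $\sigma(t_\pm)-\sigma(t)$ have norm at most $2\omega_0$ in $L^1(\Phi_1dX)$, so they are small at $0$. Hence there are $X_\pm\in Z(t_\pm)$ with $|X_\pm|\le1/2$. Since $w(t_\pm,0)\ge1/(2\omega_0)$, we have $G_\pm:=|f'(t_\pm,X_\pm)|\ge c/\omega_0$. In particular $\ve\le C\omega_0$.

Let $\ell_\pm(X)=f'(t_\pm,X_\pm)\cdot(X-X_\pm)/G_\pm$. Then
\begin{equation}\label{lin}
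|f(t_\pm)/G_\pm-\ell_\pm|\le C\omega_0\jb X^2,\qquad
|\sigma(t_\pm)-[\ell_\pm]|\le C\omega_0\jb X^2.
\end{equation}
The first bound is Taylor's formula. It shows that in the unit ball about $X$ the set $\Omega(t_\pm)$ lies between the half-spaces $\{\ell_\pm>C\omega_0\jb X^2\}$ and $\{\ell_\pm>-C\omega_0\jb X^2\}$, and this gives the second.

Thus $[\ell_+]-[\ell_-]$ is $O(\omega_0)$ in $L^1(\Phi_1dX)$. It equals $\ell_+-\ell_-$ for $|X|\le1/2$, so $|\ell_+-\ell_-|\le C\omega_0\jb X$. From $\sigma(t_-,0)\le0\le\sigma(t_+,0)$ we get $|\ell_\pm(0)|\le C\omega_0$. Therefore \eqref{lin} holds with $\ell=\ell_+-\ell_+(0)$ in place of $\ell_\pm$. By monotonicity $|\sigma(t)-[\ell]|\le C\omega_0\jb X^2$, which proves the claim on $s$. Moreover, by \eqref{f3},
\begin{equation}\label{sign}
\pm f(t,X)\ge-C\eta\jb X\qquad\text{if}\quad\pm\ell(X)>C_k\omega_0\jb X^2.
\end{equation}

We use \eqref{sign} three times, noting that $w_0\omega_0\le\sqrt2\,\eta$. At $X=\pm2C_k\omega_0\ell'$ it gives $|f(0)|\le C_k\eta$. Next, it applies at $X=\pm\rho y$, where $|y|=1$, $\ell(y)\ge1/2$ and $\rho=c_k\sqrt{w_0/\omega_0}\ge1$. Taylor's formula then yields
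\[
\rho^2|f''(0)(y,y)|\le C_k(w_0\rho+\omega_0\rho^3).
\]
These $y$ fill a fixed spherical cap, so $|f''(0)|\le C_k\eta$. Finally, each unit vector $y$ with $\ell(y)\ge0$ is within $C_k\omega_0$ of a point where \eqref{sign} applies with the sign $+$. Hence $f'(0)\cdot y\ge-C_k\eta$ for all such $y$, and so $\big|f'(0)-|f'(0)|\ell'\big|\le C_k\eta$. The derivatives of higher order are $O(\ve)=O(\eta)$.
\end{proof}

We shall also need the bounded weight $\omega_1=\ve+(\ve+|f''|)^2/w$.

\begin{Lemma}\label{division}
If $\hbar$ is small enough, depending only on $n$, then
\[
f=e\#s+\varrho,\qquad e\in S(w),\qquad \Re e\ge cw-C_k,\qquad \varrho\in S_k(\sqrt{w\omega}).
\]
Moreover $\omega_1\le C_k\omega+4s^2\omega_1$.
\end{Lemma}

\begin{proof}
If the unit ball about $X$ does not meet $Z$, then $\sigma(X)f\ge-1$ in that ball, and so $|f'(X)|\le|f(X)|+C$. When $Z=\emptyset$ we can therefore take $e=sf$. Otherwise let $D=1+\dist(\cdot,Z)$. By the decay of the kernels, $s'$ and $1-s^2$ belong to $S(D^{-1})$, and $\sigma s\ge1/2$ where $D\ge D_0$, for a fixed $D_0\ge3$. Where $D\le D_0$, Lemma~\ref{flat} gives $\omega_1\le C_k\omega$. This proves the last assertion.

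Take a partition of unity $\chi_j=\chi(\cdot-j)\ge0$, $j\in\mathbb Z^{2n}$, $\chi\in C_c^\infty$, and points $X_j\in Z$ nearest to $j$. Let $\ell_j$ be given by Lemma~\ref{flat} at $X_j$, and put $e_j=|f'(X_j)|\ell_j/\beta(\ell_j)$. For functions of $\ell_j$ the product $\#$ is the ordinary one. Hence
\[
f-e_j\#s,\quad f-e_js\ \in\ S_k\big(\sqrt{w\omega}(X_j)\jb{X-X_j}^3\big).
\]
Now $\jb{X-X_j}\le CD(X)\jb{X-j}$, and $\chi_j\in S(\jb{X-j}^{-i})$ for every $i$. So we can sum, and obtain with $L=N+4$
\[
\tilde e:=\sum_j\chi_j\#e_j\in S(wD^L),\qquad
\tilde\varrho:=f-\tilde e\#s\in S_k(\sqrt{w\omega}\,D^L).
\]
The symbol $z=1-s\#s$ belongs to $S(D^{-1})$ and commutes with $s$. The required identity and symbol bounds thus hold for
\[
e=f\#s\#\sum_{i=0}^{L-1}z^{\#i}+\tilde e\#z^{\#L},\qquad \varrho=\tilde\varrho\#z^{\#L}.
\]
Modulo $\hbar S(w)$, the symbol $e$ equals
\[
e^\circ=fs\sum_{i=0}^{L-1}(1-s^2)^i+\hat e\,(1-s^2)^L,\qquad \hat e=\sum_j\chi_je_j\ge0.
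\]
Where $D\ge D_0$ we have $e^\circ\ge|f|/2-C\ge cw-C$. Where $D\le D_0$ we have $|f-\hat es|\le C_k$, so $e^\circ\ge\hat e-C_k\ge cw-C_k$.
\end{proof}

\section{Estimates from below}\label{s3}

\subsection{The multiplier}
Let $\Lambda:I\to[0,1]$ be Lipschitz and strictly increasing. If $y_\pm$ are nondecreasing functions on $I$, then as Stieltjes measures
\begin{equation}\label{interp}
d\big((1-\Lambda)y_-+\Lambda y_+\big)=(1-\Lambda)dy_-+\Lambda\,dy_++(y_+-y_-)\,d\Lambda.
\end{equation}
We define
\[
b=\big((1-\Lambda)a_-+\Lambda a_+\big)*\Phi_2,\qquad A=b^w,\qquad B=A+c_0(2\Lambda-1)A^2.
\]
Since $\omega*\Phi_2$ is comparable to $\omega$, we have $b\in S(1)$ and $b-s\in S(\omega)$.

\begin{Lemma}\label{mult}
One can fix $\hbar,c_0>0$, depending only on $n$, so that for $u\in L^2(\R^n)$ and $t_1<t_2$
\begin{gather}
\jb{(B(t_2)-B(t_1))u,u}\ge c\int_{t_1}^{t_2}(\|u\|_\omega^2+\|Au\|^2)\,d\Lambda,\label{m1}\\
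\Re\jb{f^wu,Bu}\ge c\|Au\|_w^2-C_k(\|u\|_\omega^2+\|Au\|^2),\label{m2}\\
\|u\|_{\omega_1}^2\le C_k(\|u\|_\omega^2+\|Au\|^2).\label{m3}
\end{gather}
\end{Lemma}

\begin{proof}
Let $g=b(t_2)-b(t_1)$. By \eqref{interp} and \eqref{dom}, $g$ is a weight, $g\in S(g)$ and $g\ge c\int_{t_1}^{t_2}\omega\,d\Lambda$. Theorem~\ref{thB} gives $\jb{g^wu,u}\ge\frac12\|u\|_g^2$ for small $\hbar$. The operator
\[
A(t_2)^2-A(t_1)^2=g^wA(t_2)+A(t_1)g^w
\]
has symbol in $S(g)$, so its quadratic form is bounded by $C\|u\|_g^2$. For small $c_0$ the increments of both functions $y_\pm=\jb{(A\pm c_0A^2)u,u}$ are therefore at least $\frac14\|u\|_g^2$. Now \eqref{m1} follows from \eqref{interp}.

By Lemma~\ref{division} and $w\omega\le2$, we have $f-e\#b\in S_k(\sqrt{w\omega})$. With $v=Au$, Theorem~\ref{thB} gives
\[
\Re\jb{f^wu,Bu}\ge(c-C\hbar^{1/2}-Cc_0)\|v\|_w^2-C_k\|v\|^2-C_k\|u\|_\omega\|v\|_w,
\]
which implies \eqref{m2}. Finally $\omega_1\le C_k\omega+8b^2\omega_1$, so
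\[
\|u\|_{\omega_1}^2\le C_k\|u\|_\omega^2+C\|Au\|^2+C\hbar\|u\|_{\omega_1}^2.
\]
This proves \eqref{m3}.
\end{proof}

\begin{Prop}\label{energy}
There are constants $1\le\Gamma_1\le\Gamma_2\le\cdots$, depending only on $n$, with the following property. Let $\kappa(t)>0$ be measurable, with $\kappa$ and $1/\kappa$ bounded and $\int_I\kappa\,\Gamma_{k(t)}dt\le1$. Then
\[
\int_I\kappa\|u\|_{\omega_1}^2dt\le C\int_I\kappa^{-1}\|\partial_tu-\hbar^{-1}\kappa f^wu\|_{1/w}^2dt
\]
for every Lipschitz $u:\R\to L^2(\R^n)$ supported in the interior of $I$.
\end{Prop}

\begin{proof}
Take $d\Lambda=\kappa\Gamma_{k(t)}dt$. Apply \eqref{m1} to $u(t)$ on $[t-\delta,t]$, integrate in $t$, divide by $\delta$ and let $\delta\to0$. We get
\[
-2\Re\int\jb{\partial_tu,Bu}dt\ge c\int(\|u\|_\omega^2+\|Au\|^2)\,d\Lambda.
\]
If $\Gamma_k$ is large compared with $C_k/\hbar$, then \eqref{m2} and \eqref{m3} give
\[
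-2\Re\int\jb{\partial_tu-\hbar^{-1}\kappa f^wu,Bu}dt\ge c\int\kappa(\|u\|_{\omega_1}^2+\|Au\|_w^2)dt.
\]
Since $\|Bu\|_w\le C\|Au\|_w$, we conclude by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{A weighted estimate for quasimodes}
From now on we quantize with a parameter $h$ which tends to $0$ along a sequence. Let $J$ be an open interval, $U\subset\R^{2n}$ open, and $F,r\in C_c^\infty(\R^{1+2n})$, with $F$ real and
\begin{equation}\label{psi}
F(t',X)>0\ \Rightarrow\ F(t,X)\ge0\qquad(t'\le t\text{ in }J,\ X\in U).
\end{equation}
Let $u_h\in\mathcal S(\R^{1+n})$ satisfy, in $L^2(\R^{1+n})$ and for every $\chi\in C_c^\infty(J\times U)$,
\begin{equation}\label{quasi}
\|u_h\|+h\|\partial_tu_h\|=O(1),\qquad \|\chi^w(\partial_t-h^{-1}F^w+r^w)u_h\|=o(h^{1/4}).
\end{equation}
We write $\cH=\partial_t+iH_F$, where $H_F$ acts in $X$, and
\[
W_\kappa=\kappa h^{1/2}+|F'|+h^{-1/2}|F|,\qquad d\mu_h=|\T u_h|^2dt\,dX,\qquad d\nu_h=d\mu_h/W_1.
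\]
Given a center $X_0\in U$, we put $B_R=B(X_0,R)$ and
\[
\kappa_R(t)=\max_{|\alpha|\le3}\ \sup_{B_{2R}}R^{|\alpha|-2}|\partial_X^\alpha F(t,\cdot)|.
\]
All boxes $I\times\overline B_{2R}$ below are compact subsets of $J\times U$.

\begin{Prop}\label{weighted}
Let $\kappa\ge\kappa_R$ and $k$ be as in Proposition~\ref{energy}. Let $\phi$ be a smooth complex function, or a Lipschitz function of $t$ alone. Suppose that $E=\cH\phi$ is real and $|E|\le M_0\kappa+O(|F'|)$ in the box, with $M_0\ge1$. Put $F_h=F+hE$ and $\delta_h=h(\kappa|F'|/R)^{1/2}+h^{3/2}$. Suppose that in $B_{2R}$, for small $h$ and $t'\le t\le t''$ in $I$,
\begin{equation}\label{S}
\begin{aligned}
F_h(t')>h\kappa(t')\ &\Rightarrow\ F_h(t)\ge-h\kappa(t),\\
F_h(t')>k(t)h\kappa(t')\ &\Rightarrow\ F_h(t)\ge-\delta_h(t),\\
F_h(t'')<-k(t)h\kappa(t'')\ &\Rightarrow\ F_h(t)\le\delta_h(t).
\end{aligned}
\end{equation}
Then for $\chi\in C_c^\infty(\mathring I\times B_R)$, with $C=C(n)$,
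\[
\int|e^\phi\chi|^2\Big(\frac\kappa R+\frac{|F''|^2}{W_\kappa}\Big)d\mu_h
\le CM_0^2\int|e^\phi(\cH\chi-r\chi)|^2\frac{d\mu_h}{W_\kappa}+o(1).
\]
\end{Prop}

\begin{proof}
Take a standard cut-off $\tilde\chi\in C_c^\infty(B_{2R};[0,1])$ at scale $R$, equal to $1$ on $B_R$. Put
\[
\ve_0=\sqrt{h/\hbar},\qquad \ve=\ve_0/R,\qquad f(t,X)=\frac{(\tilde\chi F_h)(t,\ve_0X)}{\kappa(t)\ve_0^2}.
\]
For small $h$ this symbol satisfies \eqref{f1}--\eqref{f3}; for \eqref{f3}, observe that $\tilde\chi|F'|\le|(\tilde\chi F_h)'|+O(h)$ where $|F_h|\le\delta_h$. The dilation $x\mapsto\ve_0x$ turns the $h$-quantization of $h^{-1}\tilde\chi F_h$ into the $\hbar$-quantization of $\hbar^{-1}\kappa f$, and intertwines the two transforms $\T$. Over $B_R$, the weight $w$ is within a factor $CM_0$ of $W_\kappa/(\kappa h^{1/2})$.

By the symbolic calculus, $v=(e^\phi\chi)^wu_h$ satisfies
\[
(\partial_t-h^{-1}(\tilde\chi F_h)^w)v=\big(e^\phi(\cH\chi-r\chi)\big)^wu_h+o(h^{1/4}).
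\]
Apply Proposition~\ref{energy} to $v$ and divide by $h^{1/2}$. All weights are then $O(h^{-1/2})$. Since $\T g^wu_h=g\T u_h+O(h^{1/2})$ in $L^2$ for every fixed symbol $g$, the errors contribute $o(1)$.
\end{proof}

\section{Propagation along a line}\label{s4}

We keep the assumptions \eqref{psi} and \eqref{quasi}. A point of $J\times U$ is called
\begin{itemize}
\item \emph{negligible} if $\mu_h(V)\to0$,
\item \emph{regular} if $\nu_h(V)\to0$,
\item \emph{tame} if $\nu_h(V)=O(1)$,
\end{itemize}
for some neighborhood $V$ of the point. These are open conditions. Put $\D=\{F=F'=0\}$. Points where $F\neq0$ are regular. Points outside $\D$ are tame, and are regular if they are negligible. The aim of this section is:

\begin{Prop}\label{line}
Let $t_-<t_+$, and let $(t_-,X_0)$ be regular.
\begin{itemize}
\item[(i)] If $(t_+,X_0)$ is tame, every point of $(t_-,t_+)\times\{X_0\}$ at which $F'\neq0$, or at which $F''$ has a negative eigenvalue, is regular.
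\item[(ii)] If $(t_+,X_0)$ is regular, every zero of $F$ on $(t_-,t_+)\times\{X_0\}$ is negligible.
\end{itemize}
\end{Prop}

Every statement has a mirror image under $t\mapsto-t$, $F\mapsto-F$. Replacing $u_h$ by $(e^{\phi})^wu_h$ with $\partial_t\phi=r$ does not affect the three notions above and turns $r$ into $-iH_F\phi$. So we assume $r=O(|F'|)$. Constants may now depend on $F$, $r$ and the sequence $u_h$, unless we say otherwise.

Put $Q(t)=F''(t,X_0)$. If $\{t\}\times\overline B_R$ meets $\D$ and $R$ is small, Taylor's formula gives, with $C_0=C_0(n)\ge1$,
\begin{equation}\label{adm}
\kappa_R(t)<\kappa^0(t):=C_0|Q(t)|+R^{1/2}.
\end{equation}
An interval on which \eqref{adm} holds is called \emph{admissible}.

\begin{Rem}\label{ends}
Let $t'<t_1<t''$ and $(t_1,X_0)\in\D$. Suppose that $(t',X_0)$ and $(t'',X_0)$ are tame. For small $R$ there is an admissible $I\subset[t',t'']$, with $t_1$ in its interior, such that all points of $\partial I\times\overline B_R$ are tame. Indeed, take the component of $t_1$ in the closed set of those $t\in[t',t'']$ for which $\{t\}\times\overline B_R$ meets $\D$. Then move each end other than $t',t''$ to a nearby time outside this set. The same holds with ``regular'' for ``tame'' if all points outside $\D$ near the segment are regular. The two ends can be treated separately.
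\end{Rem}

\subsection{Points where $F'\ne0$}
A box $I\times B_{2R}$ is \emph{short} if $R$ is small enough and $\int_I\kappa_R\,dt<T_0$, where $T_0=T_0(n)\le1/(2\Gamma_1)$ is fixed in Lemma~\ref{simple}. Choose a smooth $\kappa>\kappa_R$ with integral less than $T_0$. Take $\int\kappa\,dt$, $(X-X_0)/R$, $h/R^2$ and $F/(\kappa R^2)$ as the new $t$, $X$, $h$ and $F$. This \emph{normalizes} the box: now $X_0=0$, $R=\kappa=1$, $|I|<T_0$, and $|r|$ is at most a small multiple of $|F'|$.

\begin{Lemma}\label{carl}
In a normalized box, let $\phi_1,\rho$ be real and smooth, with $\partial_t\phi_1=O(|F'|)$ and
\begin{gather}
\big|\partial_t\phi_1-\rho|F'|\big|\le\tfrac12\min(1,|F'|^{1/2}),\label{c1}\\
\partial_t\rho+y\cdot(H_F\phi_1)'\ge0\qquad\text{whenever }|y|=1,\ H_F=|F'|y.\label{c2}
\end{gather}
Then, for $\chi\in C_c^\infty(\mathring I\times B_1)$ and with $C=C(n)$,
\begin{equation}\label{carleman}
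\int e^{2\phi_1}|\chi|^2d\mu_h\le C\int e^{2\phi_1}|\cH\chi|^2d\nu_h+o(1).
\end{equation}
\end{Lemma}

\begin{proof}
Let $\partial_t\phi_2=-H_F\phi_1$ and $\phi=\phi_1+i\phi_2$. Then $E=\cH\phi=\partial_t\phi_1-H_F\phi_2$ is real, and $|E|\le M_1|F'|$ for some $M_1$. We apply Proposition~\ref{weighted} with $k=M_0=1$; the term with $r$ is absorbed, since $|r|^2/W_1$ is small. To verify \eqref{S} it suffices, by symmetry, to show for small $h$ and $t'\le t$ that
\begin{equation}\label{goal}
F_h(t',X)>h\ \Rightarrow\ F_h(t,X)\ge-h\min(1,|F'(t,X)|^{1/2}+h^{1/2}).
\end{equation}

Suppose that this fails along a sequence. Moving from $X$ a distance $M_1h$ in the direction of $F'(t',X)$, we reach a point where $F(t')>0$, hence $F(t)\ge0$. Thus $F_h(t,X)\ge-2M_1h|F'(t,X)|-O(h^2)$. The failure of \eqref{goal} then forces $|F'(t,X)|\ge c$ and $F_h(t,X)\le-ch$. The same argument run backwards gives $F_h(t',X)\le2M_1h|F'(t',X)|+O(h^2)$, so $|F'(t',X)|\ge c$. Also $F=O(h)$ at both points. Along a subsequence $(t',t,X)$ converges, and
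\[
h^{-1}F(t',X+hY)\to\alpha_1(d_1+n_1\cdot Y),\qquad h^{-1}F(t,X+hY)\to\alpha_2(d_2+n_2\cdot Y),
\]
with $\alpha_i>0$ and $|n_i|=1$. By \eqref{psi}, $n_1=n_2$ and $d_1\le d_2$.

On the limit segment $[t',t]\times\{X\}$ we have $F=0$ and $F'=|F'|n_1$. Indeed, at intermediate times $F\ge0$ where $F(t')>0$, and $F\le0$ where $F(t)<0$. So $H_F=|F'|y$ there, with a fixed unit vector $y$. By \eqref{c2}, $\vartheta=\rho-y\cdot\phi_2'$ is nondecreasing on the segment. By \eqref{c1},
\[
1\le\lim h^{-1}F_h(t',X)\le\alpha_1(d_1+\vartheta(t'))+\tfrac12.
\]
Hence $d_2+\vartheta(t)>0$, and $\lim h^{-1}F_h(t,X)\ge-\frac12\min(1,\alpha_2^{1/2})$. This contradicts the failure of \eqref{goal}.
\end{proof}

\begin{Lemma}\label{simple}
{\rm(i)} Let $F'(z)\neq0$, and let $\psi$ be real and smooth with $\cH\psi(z)\neq0$. If all points near $z$ with $\psi>\psi(z)$ are regular, then $z$ is negligible. In particular, where $F'\ne0$, regular and negligible points coincide.

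{\rm(ii)} Let $[t',t'']\times B_{2R}$ be short and $t'<t_1<t''$. Suppose that all points of $\{t'\}\times\overline B_R$ are regular and all points of $\{t''\}\times\overline B_R$ are tame. If $F'(t_1,X_0)\neq0$, or if all points of $\{t''\}\times\overline B_R$ are regular, then $(t_1,X_0)$ is negligible.
\end{Lemma}

\begin{proof}
(i) Normalize a small short box about $z$ in which $F'\neq0$; there $\nu_h$ is bounded. Replace $\psi$ by $\psi-|\cdot-z|^2$. Take $\phi_1=\lambda e^{\lambda_0\psi}$ and $\rho=\partial_t\phi_1/|F'|$. The left side of \eqref{c2} is $\phi_1(\lambda_0^2|\cH\psi|^2/|F'|+O(\lambda_0))$, which is positive for a fixed large $\lambda_0$. Let $\chi=1$ near $z$. For some $\delta>0$, all points of the support of $d\chi$ with $\psi\ge\psi(z)-2\delta$ are regular. Letting $h\to0$ and then $\lambda\to\infty$ in \eqref{carleman}, we find $\mu_h(\chi=1,\ \psi>\psi(z)-\delta)\to0$.

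(ii) Normalize, and put $\alpha_\eta=(|F'|^2+\eta^2)^{1/2}-\eta$. This is a convex $1$-Lipschitz function of $F'$. So $|\alpha_\eta'|\le C(n)$ and $\alpha_\eta''\ge-C(n)$; also $0\le|F'|-\alpha_\eta\le\min(\eta,|F'|)$. For $\lambda\ge1$ take $\eta=\lambda^{-2}$ and
\[
\rho=\lambda(t-t''),\qquad \phi_1=\lambda\psi_\eta,\qquad
\psi_\eta=\int_t^{t''}(t''-\tau)\,\alpha_\eta(\tau,X)\,d\tau-c_1|X|^2.
\]
Then \eqref{c1} holds, and the left side of \eqref{c2} is at least $\lambda(1-C(n)(T_0^2+c_1))$. Fix $c_1$, and then $T_0$, so that this is positive and $\psi_\eta\le-c_1/8$ for $|X|\ge1/2$. Note that $\psi_\eta\to\psi_0$ uniformly as $\lambda\to\infty$, and that $\psi_0(t_1,0)\ge0$.

Use \eqref{carleman} with $\theta(t)\chi(X)$, where $\chi=1$ on $B_{1/2}$ and $\dot\theta$ is supported within a small distance $\delta$ of $t'$ and $t''$. Let $h\to0$. The term $H_F\chi$ contributes $O(e^{-c_1\lambda/4})$, because $|H_F\chi|^2/W_1\le C$. The end $t'$ contributes $0$. The end $t''$ contributes $O(e^{C\lambda\delta^2})$, and contributes $0$ if it is regular. If $F'(t_1,0)\ne0$, then $\psi_0(t_1,0)>0$, and we take $C\delta^2<\psi_0(t_1,0)$. In both cases the result follows as $\lambda\to\infty$.
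\end{proof}

\subsection{Points of $\D$}
Here we use weights which depend on $t$ alone. For $\chi\in C_c^\infty(B_R)$ and an interval $I$ we put
\[
\mathcal N(g)=\int_{I\times B_R}g(t)|\chi(X)|^2d\nu_h,\qquad
\mathcal R_h=\int_{I\times B_R}|F'|\,d\mu_h.
\]
We always have $\mathcal R_h=O(1)$. By Lemma~\ref{simple}(i), $\mathcal R_h\to0$ if all points of $I\times\overline B_R$ outside $\D$ are regular. Let $T_1=1/(4C_0\Gamma_1)$.

\begin{Lemma}\label{double}
Let $\int_{t_0}^{t_2}|Q|\,dt<T_1$, and let $Q\ne0$ on a compact interval $J_1\subset[t_0,t_2]$. Let $R$ be small, $I\subset[t_0,t_2]$ admissible and $\theta\in C^\infty(I;[0,1])$.

{\rm(i)} If $\theta$ vanishes near $\partial I$, then
\[
\mathcal N(\theta^21_{J_1})\le C\mathcal N(\dot\theta^2/\kappa^0)+O(\mathcal R_h)+o(1).
\]

{\rm(ii)} Let $(t_2,X_0)\in\D$. Let $J_2\subset I$ be a fixed compact interval to the right of $J_1$, ending at $t_2$, on which $Q(t)(y,y)<0$ for some unit vector $y$. Let $\theta$ vanish near the left end of $I$ and equal $1$ on $J_2$. Then for every $\epsilon>0$ and $R\le R_\epsilon$,
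\[
\mathcal N(\theta^21_{J_1})\le\epsilon\,\mathcal N(1_{J_2})+C_\epsilon\mathcal N(\dot\theta^2/\kappa^0)+O(\mathcal R_h)+o(1).
\]
The constants $C$ and $C_\epsilon$ do not depend on $R,I,\chi,\theta$.
\end{Lemma}

\begin{proof}
Part (i) is Proposition~\ref{weighted} with $\phi=0$, $k=1$ and $\kappa=\kappa^0$, since $|H_F\chi-r\chi|^2/W_\kappa=O(|F'|)$.

For (ii) put $q(t)=-Q(t)(y,y)$. By Fubini's theorem we can move $y$ slightly so that $q(t)\neq0$ for almost every $t$ with $Q(t)\neq0$. Let $[t_a,t_2]\subset[t_0,t_2]$ be the maximal interval on which $(t,X_0)\in\D$. On it $q\ge0$, by \eqref{psi}. By admissibility, the length of $I\setminus[t_a,t_2]$ tends to $0$ with $R$. So, with $\mathcal A=\{t\in I:q(t)\ge\eta\}$,
\begin{equation}\label{passive}
\int_{I\setminus\mathcal A}\kappa^0dt\to0\qquad\text{as }\eta,R\to0.
\end{equation}

Let $\Omega_+(t)=\bigcup_{t'\in I,\,t'\le t}\{X\in U:F(t',X)>0\}$, and let $X\in B_{2R}$. For a fixed large $C$ we have $F(t_2,X\pm CRy)<0$, so these two points are outside $\Omega_+(t)$. If $X\in\Omega_+(t)$, let $(-d_-,d_+)$ be the component of $0$ in $\{x:X+xy\in\Omega_+(t)\}$ and put $G(t,X)=d_-d_+/2$. Otherwise put $G(t,X)=0$. The function $G$ is nondecreasing in $t$. Since $F(t)$ vanishes at $X\pm d_\pm y$, the error formula for linear interpolation gives
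\begin{equation}\label{green}
\max(F,0)=(q(t)+O(R))\,G.
\end{equation}

Fix an integer $\lambda\ge1$, then $\eta$ small, then $R$ small. Define
\[
(\dot\phi,\kappa,k)=(-\lambda q,\ \kappa^0,\ 1)\ \text{ on }\mathcal A,\qquad
(\dot\phi,\kappa,k)=(0,\ (\lambda+1)\kappa^0,\ \lambda)\ \text{ on }I\setminus\mathcal A.
\]
By \eqref{passive}, $\int_I\kappa\Gamma_k\,dt\le1$. We check \eqref{S} with the help of \eqref{green} and $\kappa^0\ge|q|+R^{1/2}$.

If $F_h(t')>h\kappa(t')$, then $G(t')>(\lambda+\frac12)h$, whether $t'\in\mathcal A$ or not. Hence $F_h(t)\ge0$ for $t\ge t'$. Now let $F_h(t'')<-k(t)h\kappa(t'')$ with $t\le t''$. If $F(t'')<0$, then $F_h(t)\le F(t)\le0$. Otherwise both $t$ and $t''$ belong to $\mathcal A$, and $G(t'')\le(\lambda-\frac12)h$. Again $F_h(t)\le0$.

Apply Proposition~\ref{weighted} with $M_0=\lambda$ and the cut-off $\theta\theta_2\chi$, where the fixed function $\theta_2(t)$ passes from $1$ to $0$ inside the right half of $J_2$. For small $\eta$ we have $J_2\subset\mathcal A$, so $\phi$ is larger on $J_1$ than on this half by at least $c\lambda$. The coefficient of $\mathcal N(1_{J_2})$ is therefore at most $C\lambda^3e^{-2c\lambda}$, which is less than $\epsilon$ for large $\lambda$.
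\end{proof}

We shall use twice the following consequence of \eqref{psi}. Let $(t',X),(t,X)\in\D$ with $t'<t$. Then
\begin{equation}\label{neg}
F''(t,X)\not\ge0,\quad F''(t',X)\neq0\quad\Rightarrow\quad F''(t',X)\not\ge0.
\end{equation}
Indeed, $F''(t',X)\le0$ on the open cone where $F''(t,X)<0$.

\begin{Lemma}\label{tame}
If $(t_\pm,X_0)$ are tame, $t_-<t_1<t_+$ and $Q(t_1)\ne0$, then $(t_1,X_0)$ is tame.
\end{Lemma}

\begin{proof}
We may assume that the point lies in $\D$. Let $[t_a,t_b]\subset[t_-,t_+]$ be the maximal interval containing $t_1$ on which $(t,X_0)\in\D$. Remark~\ref{ends} gives admissible intervals $I$ with tame ends, which shrink to $[t_a,t_b]$ as $R\to0$.

Choose small compact intervals $J_1<\dots<J_l$ in $(t_a,t_b)$, $l\ge0$, on which $Q\ne0$, so that $\int|Q|<T_1/10$ over each of them and over each remaining gap. By \eqref{neg} we can arrange that, for some $j$ and some vectors $y_i$, the function $Q(t)(y_i,y_i)$ is negative on $J_i$ for $i\le j$ and positive on $J_i$ for $i>j$.

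Take $\chi=1$ near $X_0$. Put $\mathcal N_i=\mathcal N(1_{J_i})$ for $1\le i\le l$, and $\mathcal N_i=0$ otherwise. A time cut-off near $\partial I$ contributes $O(1)$. So Lemma~\ref{double} and its mirror image give
\begin{align*}
\mathcal N_i&\le\epsilon_i\mathcal N_{i+1}+C_{\epsilon_i}\mathcal N_{i-1}+O(1)&&(1\le i<j),\\
\mathcal N_i&\le\epsilon_i\mathcal N_{i-1}+C_{\epsilon_i}\mathcal N_{i+1}+O(1)&&(j+1<i\le l),\\
\mathcal N_j+\mathcal N_{j+1}&\le C(\mathcal N_{j-1}+\mathcal N_{j+2})+O(1).
\end{align*}
Choose $\epsilon_{j-1}=\epsilon_{j+2}=1/(4C)$. Choose the other $\epsilon_i$ successively, moving outwards, so that $C_{\epsilon_i}\epsilon_{i-1}\le\frac12$ on the left and $C_{\epsilon_i}\epsilon_{i+1}\le\frac12$ on the right. Then fix $R$. By induction from the two ends, $\mathcal N_i\le2\epsilon_i\mathcal N_{i+1}+O(1)$ for $i<j$, and $\mathcal N_i\le2\epsilon_i\mathcal N_{i-1}+O(1)$ for $i>j+1$. The third inequality now shows that all $\mathcal N_i$ are bounded. To finish, apply Lemma~\ref{double}(i) with $\theta=1$ near $t_1$ and $\dot\theta$ supported in the neighboring intervals $J_i$ or near $\partial I$.
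\end{proof}

\begin{Lemma}\label{regular}
Let $(t',X_1)$ be regular, $t'<t_1$ and $\int_{t'}^{t_1}|F''(t,X_1)|dt<T_1$. Suppose that all points outside $\D$ near $[t',t_1]\times\{X_1\}$ are regular. If $(t_1,X_1)$ is tame and $F''(t_1,X_1)\not\ge0$, then $(t_1,X_1)$ is regular.
\end{Lemma}

\begin{proof}
Choose a small ball $V$ about $X_1$, a small interval $J_1$ centered at $t_1$, and a small interval $J_2$ just to its right, ending at $t_2$. We can do this so that the hypotheses persist on $[t',t_2]\times V$, and so that near $(J_1\cup J_2)\times\overline V$ the measures $\nu_h$ are bounded and $F''(y,y)<0$ for a fixed $y$. Let $\nu$ be any weak limit of a subsequence of $\nu_h$ there. Let $\nu^1,\nu^2$ be the projections to $V$ of its restrictions to $\mathring J_1\times V$ and $J_2\times V$. It suffices to show that $\nu^1=0$.

Fix $\epsilon>0$ and a center $X_0\in V$. A point of $J_1\times\{X_0\}$ is regular if it is followed on this line, up to time $t_2$, by a point outside $\D$. This follows from Remark~\ref{ends} and Lemma~\ref{double}(i). If all points of $J_1\times\{X_0\}$ are regular, then $\nu^1=0$ near $X_0$. Otherwise let $(t_3,X_0)$ be the first non-regular one. Then $[t_3,t_2]\times\{X_0\}\subset\D$. Remark~\ref{ends} provides a regular left end, and Lemma~\ref{double}(ii) gives $\int|\chi|^2d\nu^1\le\epsilon\int|\chi|^2d\nu^2$ for all $\chi$ supported close enough to $X_0$. So $\nu^1\le\epsilon\nu^2$ near each point of $V$, hence in $V$. Now let $\epsilon\to0$.
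\end{proof}

\subsection{Proof of Proposition~\ref{line}}
(i) Take $\delta_0>0$ such that $(t_-,X)$ is regular and $(t_+,X)$ is tame for $|X-X_0|\le\delta_0$. In the cylinder between these two balls, let $\mathcal B$ be the closure of the set of non-regular points at which $F'\ne0$ or $F''\not\ge0$. Points of $\mathcal B$ are non-regular, so $F=0$ on $\mathcal B$. Put
\[
\psi=|X-X_0|^2+\epsilon(t-t_-),\qquad 0<\epsilon(t_+-t_-)<\delta_0^2.
\]
If (i) fails, the minimum of $\psi$ on $\mathcal B$ is attained at an interior point $z_*=(t_*,X_*)$ of the cylinder. By Lemma~\ref{simple}(i), applied to $-\psi$, we have $z_*\in\D$.

Write $Q_*(t)=F''(t,X_*)$, and let $T_2<T_1$ be a sufficiently small constant depending on $n$. There is a tame point $(t'',X_*)$ with $t''>t_*$ and $\int_{t_*}^{t''}|Q_*|<T_2$. Indeed, either $t''=t_+$ will do, or we can choose $t''$ with $Q_*(t'')\neq0$ and use Lemma~\ref{tame}.

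We first prove that every $z_1=(t_1,X_1)$ close to $z_*$, with $F(z_1)=0$ and $F'(z_1)\neq0$, is regular. Take $X_1$ as center. It is enough to find a small $R$ and $t'<t_1$ such that
\begin{equation}\label{bottom}
\text{all points of }\{t'\}\times\overline B_R\text{ are regular},\qquad\int_{t'}^{t_1}\kappa_R\,dt<T_0/2.
\end{equation}
In fact, the construction of Remark~\ref{ends} then extends this box beyond $t_1$, and not beyond $t''$, to a short box with a tame right end. So Lemma~\ref{simple}(ii) applies.

Let $[t_a,t_*]$ be the maximal interval ending at $t_*$ on which $(t,X_*)$ is non-regular. By the minimality of $\psi(z_*)$, we have $(t,X_*)\in\D$ and $Q_*(t)\ge0$ for $t_a\le t<t_*$.

\emph{Case 1: $Q_*=0$ on $[t_a,t_*)$, which may be empty.} Take $X_*$ as center for the moment. Let $[t_R,t_*]$ be the maximal interval of times at which $\overline B_R$ contains a non-regular point. Then $t_R\to t_a$ as $R\to0$. For $t\le t_*-R^{2/3}$ we have $\psi<\psi(z_*)$ in this ball, so the non-regular point lies in $\D$ and \eqref{adm} holds. At the remaining times $F$ has a zero in the ball and $F'=O(R^{2/3})$ there, so $\kappa_R=O(R^{-1/3})$. Therefore $\int_{t_R}^{t_*}\kappa_R\,dt\to0$. Fix a small $R$, and fix $t'$ slightly less than $t_R$ such that $\{t'\}\times\overline B_R$ is regular and $\int_{t'}^{t_*}|Q_*|<T_2$. Then \eqref{bottom} holds at $z_*$, and so for all $z_1$ close to $z_*$.

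\emph{Case 2: otherwise.} Fix $t'\in[t_a,t_*)$ with $Q_*(t')\neq0$ and $\int_{t'}^{t_*}|Q_*|<T_2$. A neighborhood of $(t',X_*)$ is disjoint from $\mathcal B$. Let $Y$ be a point nearest to $X_1$ with $(t',Y)\in\D$, and put $d=|Y-X_1|\le|X_*-X_1|$. We have $F(t',Y\pm y)>0$ for all small $y\ne0$ in a cone of absolute aperture about a top eigenvector of $Q_*(t')$. Hence $F(t,Y\pm y)\ge0$ for $t\ge t'$. For small $\rho>0$ this gives
\[
F(t,Y)\ge0,\qquad |F'(t,Y)|\le C_1\big(F(t,Y)/\rho+H(t)\rho\big),
\]
where $C_1=C_1(n)$ and $H(t)$ is the supremum of $|F''(t,\cdot)|$ in a small ball about $X_*$.

Since $X_1$ is a limit of points where $F(t_1)<0$, we have $F(t,X_1)\le0$ for $t\le t_1$. So $F(t,Y)\le|F'(t,Y)|d+H(t)d^2$. If $d=0$, letting $\rho\to0$ would give $F'(z_1)=0$. Thus $d>0$, and $\rho=2C_1d$ gives
\[
|F(t,Y)|+d\,|F'(t,Y)|\le C(n)H(t)d^2\qquad(t'\le t\le t_1).
\]
For $R=d/2$ we get $\kappa_R\le C(n)H+O(R)$. The set $\{t'\}\times\overline B_R$ meets neither $\D$ nor $\mathcal B$, so its points are regular. This proves \eqref{bottom}.

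We now know that all points outside $\D$ near $z_*$ are regular. By the minimality of $\psi(z_*)$, the same holds near $[t',t_*]\times\{X_*\}$. Let $z_1=(t_1,X_1)\in\D$ be close to $z_*$, with $F''(z_1)\not\ge0$. It is tame by Lemma~\ref{tame}. The point $(t',X_1)$ is regular: this is clear in Case 1, and in Case 2 it follows from \eqref{neg} and $(t',X_1)\notin\mathcal B$. So $z_1$ is regular by Lemma~\ref{regular}. We conclude that $z_*\notin\mathcal B$, a contradiction.

(ii) Apply (i) and its mirror image to all lines near the given one. All points near the segment at which $(F,F',F'')\neq0$ are then regular. Points with $F'\ne0$ are negligible by Lemma~\ref{simple}(i). If $(t_1,X_0)\in\D$, we can choose regular points $(t',X_0)$, $(t'',X_0)$ with $t'<t_1<t''$ and $\int_{t'}^{t''}|Q|<T_2$. Remark~\ref{ends} gives a short box with regular ends, and Lemma~\ref{simple}(ii) applies.\qed

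\section{Reduction to the model and proof of the main Theorem}\label{s5}

Only a neighborhood of $K$ matters for part (i), so we may suppose that $M$ is compact. Put $P_1=(1-\Delta)^{(1-m)/2}P^*$. On $T^*M\setminus0$, $hP_1$ is a semiclassical operator whose principal symbol $p_1$ is a positive multiple of $\bar p$. We call \emph{test operator} a semiclassical operator of order zero with compact microsupport in $T^*M\setminus0$.

\begin{Prop}\label{global}
Under the hypotheses of Theorem~\ref{main}, let $v_h\in\mathcal E'(K)$ be bounded by a power of $1/h$ in some Sobolev norm. Suppose that $\|Sv_h\|=O(1)$ and $\|SP_1v_h\|=o(h^{1/4})$ for all test operators $S$. Then $\|Sv_h\|\to0$ for all of them.
\end{Prop}

\begin{proof}
Call $\zeta\in T^*M\setminus0$ \emph{negligible} if $\|Sv_h\|\to0$ for some $S$ elliptic at $\zeta$. Call it \emph{good} if in addition either $\|Sv_h\|=o(h^{1/4})$, or $d\Re p_1$ and $d\Im p_1$ are independent at $\zeta$. Both conditions are open. Points not over $K$ are good. At non-characteristic points $\|Sv_h\|=o(h^{5/4})$. At a characteristic point over $K$ with $\{\Re p_1,\Im p_1\}\neq0$, this bracket is positive by $(\Psi)$. There the positivity of $[P_1^*,P_1]$ gives the classical bound
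\[
\|Sv_h\|\le Ch^{1/2}\|P_1Sv_h\|+O(h^\infty)=O(h^{1/2}).
\]

Suppose that $\zeta$ is not negligible. By \eqref{N} it lies on an interval of a semi-bicharacteristic $\gamma$, an integral curve of $H_{\Re qp_1}$, with good endpoints. Let $\gamma([t_1,t_2])$ be the maximal arc containing $\zeta$ which has no good point. It is embedded and characteristic, and good points of $\gamma$ accumulate at both its ends. If $d\Re p_1$ and $d\Im p_1$ are independent at $\gamma(t_1)$, put $t_3=t_1$. Otherwise let $[t_1,t_3]\subset[t_1,t_2]$ be the maximal interval on which they are dependent. Put $\gamma_0=\gamma([t_1,t_3])$.

\emph{The normal form.} We follow \cite[Proposition 26.4.13]{H2}. Choose symplectic coordinates $(t,\tau,X)$ near $\gamma_0$ with $\Re qp_1=\tau$ and $\gamma(t)=(t,0,0)$. Malgrange's division theorem \cite[Theorem 7.5.6]{H2} and a partition of unity in $t$ give $\tau=q_1p_1-g(t,X)$, where $q_1\neq0$ and $g=0$ on $\gamma_0$. If $t_3>t_1$, then also $dg=0$ on $\gamma_0$. Use the Hamilton flow of $\Re g$ as a further canonical transformation. It preserves $t$ and $\gamma_0$, and gives
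\[
q_1p_1=\tau+iF(t,X).
\]
By $(\Psi)$, \eqref{psi} holds in a neighborhood $J\times U$ of $[t_1,t_3]\times\{0\}$.

The chart is contractible. So it is quantized by a compactly microlocalized semiclassical Fourier integral operator $\mathcal U$, elliptic near $\gamma_0$ (\cite[Chapter 8]{GS}, \cite[Chapter 11]{Z}). Put $u_h=\mathcal Uv_h$ and shrink $J\times U$. By Egorov's theorem, $(\tau+iF+hr_1)^wu_h=o(h^{5/4})$ microlocally near $\gamma_0$, for some symbol $r_1$. Dividing $r_1$ by $\tau+iF$, we may take it independent of $\tau$. Away from $\tau=0$ we have $u_h=o(h^{5/4})$ microlocally. Thus \eqref{quasi} holds.

A point $(t,X)$ is negligible in the sense of Section~\ref{s4} exactly when $(t,0,X)$ is negligible. If $(t,0,X)$ is good, then $(t,X)$ is regular. Indeed, either $F'\neq0$ there, or $\mu_h=o(h^{1/2})$ nearby; the case $\partial_tF\neq0$ is that of a non-zero bracket.

\emph{Every point $(t_0,0)$, $t_0\in J$, at which $F'\neq0$ is regular.} Suppose not. By Lemma~\ref{simple}(i) and Theorem~\ref{thC}, there is a small arc $\mathcal C$ of the integral curve of $H_{F(t_0)}$ through $0$ such that no point of $\{t_0\}\times\mathcal C$ is regular. By Proposition~\ref{line}(i) and its mirror image, no point of $J\times\mathcal C$ is regular. So $F=0$ on $J\times\mathcal C$. By \eqref{psi}, $F'(t,X)$ is then parallel to $F'(t_0,X)$ there. Hence the surface $\{\tau=0,\ t\in J,\ X\in\mathcal C\}$ is characteristic, and the Hamilton fields of $\tau$ and $F$ are tangent to it. It therefore contains $\gamma(t)$ for $t$ near $t_1$. But it contains no good point, a contradiction.

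\emph{Conclusion.} In particular $dF=0$ at $\gamma(t_1)$, since this point is not good. The line $J\times\{0\}$ has a regular point to the left of $t_1$. This is clear if it leaves $\D$ there. If it does not, then $H_{\Re qp_1}$ is tangent to it, so it coincides with $\gamma$ just before $t_1$ and contains good points. In the same way there is a regular point to the right of $t_3$: if the line stays in $\D$, it coincides with $\gamma$, and then $t_3=t_2$ by maximality.

By Proposition~\ref{line}(ii), all points of $\gamma_0$ are negligible. If $t_3<t_2$, there are points of $\gamma$ just after $t_3$ at which $d\Re p_1$ and $d\Im p_1$ are independent. They are negligible, hence good, which is impossible. So $t_3=t_2$, and $\zeta\in\gamma_0$ is negligible. This contradiction ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(i) We must show that $v\in\mathcal E'(K)$ and $P_1v\in H^{s+1/4}$ imply $v\in H^s$. Let $\Delta_j$, $j\ge0$, be a Littlewood--Paley decomposition on $M$, and put
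\[
\alpha_j=2^{js}\|\Delta_jv\|,\qquad\beta_j=2^{j(s+1/4)}\|\Delta_jP_1v\|+2^{-j}.
\]
We use the standard envelopes $\alpha_j^*=\sup_i2^{-L|i-j|}\alpha_i$ and $\beta_j^*$, with $L\ge1$ so large that $\alpha^*$ is finite. Note that $\beta^*\in\ell^2$. We claim that for some $C$
\begin{equation}\label{env}
\alpha_j\le\tfrac12\alpha_j^*+C\beta_j^*\qquad\text{for all }j.
\end{equation}
Otherwise $\alpha_j>\alpha_j^*/2$ and $\beta_j^*=o(\alpha_j)$ along a sequence $j\to\infty$. Then Proposition~\ref{global} applies to $h=2^{-j}$ and $v_h=v/\|\Delta_jv\|$, and contradicts $\|\Delta_jv_h\|=1$. Taking envelopes in \eqref{env} gives $\alpha^*\le2C\beta^*$, so $v\in H^s$.

Parts (ii) and (iii) follow from (i) by the argument of \cite{DH} (see the proof of \cite[Theorem 26.1.7]{H2}), which we recall. By (i), $N(K)\subset C^\infty$. The closed graph theorem and Rellich's lemma show that it has finite dimension. By homogeneity and compactness, the hypotheses also hold for small compact neighborhoods $K'$ of $K$. The finite dimensional spaces $N(K')$ decrease to $N(K)$, so we can fix $K'$ with $N(K')=N(K)$. The closed graph theorem and Rellich's lemma now give, for every $s\in\R$,
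\begin{equation}\label{apriori}
\|v\|_{H^{s+m-5/4}}\le C_s\|P^*v\|_{H^s},\qquad v\in\mathcal E'(K'),\quad v\perp N(K).
\end{equation}
For finite $s$, the Hahn--Banach theorem yields (iii), with $V$ the interior of $K'$.

For $s=+\infty$, consider $P$ as a map from $C^\infty(M)$ to its quotient by the functions flat on $K'$. The dual of this quotient is $\mathcal E'(K')$. By \eqref{apriori}, the intersection of $P^*\mathcal E'(K')$ with each closed ball of each $H^s$ is weakly closed. So $P^*\mathcal E'(K')$ is weakly closed by the Krein--\v Smulian theorem. The range of $P$ is therefore closed, and it equals the annihilator of $N(K)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Take $K=\{x_0\}$. At each characteristic point over $x_0$, one of $H_{\Re p}$ and $H_{\Re ip}$ has non-zero projection to $M$. So \eqref{N} holds. Moreover $N(K)=\{0\}$, because its elements are smooth and supported at a point.
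\end{proof}

\appendix
\section{}

A \emph{weight} of exponent $N$ is a function $g>0$ on $\R^{2n}$ with $g(X)\le Cg(Y)\jb{X-Y}^N$. We write $a\in S(g)$ if $|\partial^\alpha a|\le C_\alpha g$ for all $\alpha$. For $0<\hbar\le1$, let $a^w=a^w(x,\hbar D_x)$ be the Weyl quantization, and define $\#$ by $(a_1\#a_2)^w=a_1^wa_2^w$. The bounds below are uniform in $\hbar$. They depend only on the constants of the weights and on finitely many semi-norms. For the first theorem see \cite[Section 18.5]{H2}, \cite[Chapter 4]{Z} and \cite[Section 3]{D2}.

\begin{Th}\label{thA}
If $a_i\in S(g_i)$, then $a_1\#a_2\in S(g_1g_2)$, and the product is continuous for pointwise convergence on bounded sets of symbols. If also $a_i'\in S(\tilde g_i)$, then $a_1\#a_2-a_1a_2\in\hbar S(\tilde g_1\tilde g_2)$. If $a_1,a_2$ are functions of the same real linear form, then $a_1\#a_2=a_1a_2$.
\end{Th}

Let $\varphi_X$ be the normalized Gaussian coherent state centered at $X$. The transform $\T u(X)=(2\pi\hbar)^{-n/2}\jb{u,\varphi_X}$ is an isometry of $L^2(\R^n)$ into $L^2(\R^{2n})$. We put $\|u\|_g^2=\int g|\T u|^2dX$, so that $|\jb{u,v}|\le\|u\|_g\|v\|_{1/g}$. The next estimate is standard, and we include its short proof.

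\begin{Th}\label{thB}
If $g,g_1$ are weights and $a\in S(g)$, then
\[
\int g_1|\T a^wu-a\T u|^2dX\le C\hbar\,\|u\|^2_{g^2g_1}.
\]
In particular $\|a^wu\|_{g_1}\le C\|u\|_{g^2g_1}$, and $\jb{a^wu,u}=\int a|\T u|^2dX+O(\hbar^{1/2})\|u\|_g^2$.
\end{Th}

\begin{proof}
The function $\T a^wu-a\T u$ is the image of $\T u$ under the integral operator with kernel $(2\pi\hbar)^{-n}\jb{(a^w-a(X))\varphi_Y,\varphi_X}$. The cross Wigner function of $\varphi_Y$ and $\varphi_X$ is a Gaussian of width $\hbar^{1/2}$, centered at $(X+Y)/2$, times a plane wave of frequency $|X-Y|/\hbar$. Integration by parts bounds the kernel by $C_j\hbar^{1/2-n}g(X)\jb{(X-Y)/\hbar^{1/2}}^{-j}$ for every $j$. Schur's test gives the result.
\end{proof}

The last tool is Bony's invariance theorem \cite[Th\'eor\`eme 2.1]{Bo}.

\begin{Th}\label{thC}
Let $\Sigma$ be a relatively closed subset of an open set $O$ of a Euclidean space, and let $Y$ be a smooth real vector field in $O$. Suppose that $Y(z)\cdot(z-z_0)=0$ whenever $z\in\Sigma$ lies on the boundary of an open ball in $O\setminus\Sigma$ with center $z_0$. Then every integral curve of $Y$ which meets $\Sigma$ is contained in $\Sigma$.
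\end{Th}

\end{document}
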